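\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\section*{Finite-Size Scaling in the Long-Range Ising Chain:\\ Proof of the Square-Root Law}
\end{center}

\begin{abstract}
We consider the periodic Ising chain with interaction $1/r^{1+\sigma}$ at its bulk critical temperature, for small $\eps=2\sigma-1\ge0$. Field theory predicts that the Binder ratio leaves its mean-field value as $\sqrt\eps$, whereas simulations have indicated a linear law. We prove that the square-root law is the true one, and we establish the coefficients of $\sqrt\eps$ and of $\eps$. The result is uniform in the size $L$, the expansion parameter being $[\eps/(1-L^{-\eps})]^{1/2}$. No weak-coupling or hierarchical approximation is made.
\end{abstract}

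\subsection*{1. Finite systems and the Binder ratio}

A finite sample has no sharp phase transition. Nevertheless, finite-size scaling (FSS) asserts that at the bulk critical temperature the distribution of its magnetization $M$ has a universal shape. The usual measure of this shape is the Binder ratio $Q_L=\langle M^2\rangle^2/\langle M^4\rangle$.

For a long-range (LR) interaction $1/r^{d+\sigma}$, the distance $\eps=2\sigma-d$ from the upper critical dimension can be varied continuously. Here the renormalization group (RG) gives an expansion of the critical Binder ratio in $\sqrt\eps$, while the Monte Carlo data look linear in $\eps$. Tonchev's review \cite{T} lists this conflict as unresolved. Two questions arise:

a) Which law does a lattice spin model actually obey?

b) How can a square root emerge, when a finite sample depends smoothly on its couplings?

We answer both for the Ising chain. The answer to the first is the square root. The answer to the second is that size and dimensionality enter through the single variable
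\begin{equation}
\Lambda=\Lambda(L)=\frac{1-L^{-\eps}}{\eps}\qquad(\Lambda=\ln L\ \text{for}\ \eps=0).
\end{equation}
The expansion is in $\Lambda^{-1/2}$, which is analytic in $\eps$ at fixed $L$ and tends to $\sqrt\eps$ as $L\to\infty$.

\textsc{Geometry}: The spins $S_x=\pm1$ occupy the line $\Z$ or the ring $\Z_L$. There is no external field, and the weight of a configuration is $\exp[\frac12\sum_{x,y}K(x-y)S_xS_y]$. On the line
\[
K(x)=\beta_c|x|^{-1-\sigma}\quad(x\ne0),\qquad \sigma=\frac{1+\eps}2,\qquad 0\le\eps\le\frac15,
\]
where $\beta_c=\beta_c(\sigma)$ is the critical inverse temperature of the infinite chain. The value $K(0)$ has no effect on the measure.

\textsc{Boundary conditions}: On the ring every coupling function is summed over its periodic images, $K(x)\to\sum_{n\in\Z}K(x+nL)$.

\subsection*{2. The finite-size scaling law}

The $\sqrt\eps$-expansion originates in the separate treatment of the zero mode by Br\'ezin and Zinn-Justin and by Rudnick, Guo and Jasnow \cite{BZ}. It was carried over to LR interactions by Luijten \cite{L} and by Chamati and Tonchev \cite{CT}. These are formal one-loop calculations in the continuum $\varphi^4$ theory. Luijten also simulated Ising models in $d=1,2$. He found a linear dependence on $\eps$, and left the discrepancy unexplained.

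What is known rigorously? Below the upper critical dimension, Slade \cite{S} computed bulk exponents of the weakly coupled LR $\varphi^4$ model to order $\eps$. FSS at leading order has been proved for weakly coupled $\varphi^4$ models at and above the upper critical dimension \cite{MPS,P}; see also the predictions in \cite{LPS}. For the LR Ising model at $\eps=0$, Panis \cite{Pa} proved that the bulk scaling limits are Gaussian. We know of no earlier proof of a $\sqrt\eps$ term in FSS.

Our result is expressed through the moments
\[
m_n(\theta)=\frac{\int s^ne^{-\theta s^2-s^4}ds}{\int e^{-\theta s^2-s^4}ds}.
\]

\medskip\noindent\textbf{Theorem.} \emph{Fix $0<\delta<1/2$ and an integer $n\ge1$, and put}
\begin{equation}\label{theta}
\theta=\sqrt2\,\zeta(1/2)\,\Lambda^{-1/2},
\end{equation}
\emph{where $\zeta$ is Riemann's function. There is $\Lambda_0$ such that, uniformly in all $\eps\ge0$ and $L$ with $\Lambda\ge\Lambda_0$, the magnetization $M=\sum_xS_x$ of the ring satisfies}
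\begin{align}
\frac{\langle M^{2n}\rangle}{\langle M^2\rangle^n}&=\frac{m_{2n}(\theta)}{m_2(\theta)^n}+O(\Lambda^{-3/2+\delta}),\label{main}\\
\frac{\beta_c\langle M^2\rangle}{L}&=\frac{3}{\pi\sqrt2}\,\Lambda^{1/2}L^\sigma\left[m_2(\theta)+O\Big(\frac{\ln\Lambda}{\Lambda}\Big)\right].\label{chi}
\end{align}

The condition $\Lambda\ge\Lambda_0$ means that $\eps$ is small and $L$ is large, with no relation imposed between them. Expanding (\ref{main}) for $n=2$ gives
\begin{equation}\label{Q}
Q_L=Q_0+Q_1\Lambda^{-1/2}+Q_2\Lambda^{-1}+O(\Lambda^{-3/2+\delta}).
\end{equation}
With $\varrho=\Gamma(3/4)/\Gamma(1/4)$, the coefficients are $Q_0=4\varrho^2\approx0.4569$ and
\begin{align*}
Q_1&=\sqrt2\,\zeta(1/2)\Big(4\varrho-\frac1{2\varrho}\Big)Q_0\approx0.1202,\\
Q_2&=2\zeta(1/2)^2\Big(13\varrho^2+\frac1{16\varrho^2}-2\Big)Q_0\approx0.0627 .
\end{align*}

\textsc{Nota bene}: Every limit point of $Q_L$ as $L\to\infty$ equals $Q_0+Q_1\sqrt\eps+Q_2\eps+O(\eps^{3/2-\delta})$. This is the field-theoretic prediction of \cite{L}. A law linear in $\eps$ is thus excluded near $\eps=0$.

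In the proof we switch on the couplings in order of increasing range, with the temperature fixed at its critical value. This idea is taken from Hutchcroft's work on LR percolation \cite{H}, and the resulting equations are of Polchinski's type \cite{Po}. Two observations make them tractable here. The signs of the Ursell functions close the infinite hierarchy from above. Also, a band-limited cutoff separates the zero mode of the ring exactly.

Throughout, $C$ and $c$ denote positive constants independent of $\eps$, $L$ and the scale. We write $f\lesssim g$ for $f\le Cg$.

\subsection*{3. Correlation inequalities and the truncated model}

For even $n$, let $V_n$ be the joint cumulant (Ursell function) of $n$ spins multiplied by $(-1)^{n/2-1}$. Let $G=V_2$. Besides the Griffiths inequalities, we use the following results. The first four hold for any finite system with ferromagnetic pair couplings.

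\begin{enumerate}
\item[(A)] $V_n\ge0$ \cite{Sh}, and $V_n$ is nondecreasing in every coupling \cite{CJN}. Sites may be repeated.

\item[(B)] With $S_Y=\prod_{x\in Y}S_x$, one has \cite{N,A}
\begin{gather*}
\langle S_YS_uS_v\rangle-\langle S_Y\rangle G(u,v)\le\sum_{x\in Y}G(x,u)\langle S_{Y\setminus x}S_v\rangle,\\
V_4(x_1,\dots,x_4)\le2\sum_u\prod_{i=1}^4G(u,x_i).
\end{gather*}

\item[(C)] If $0\in I$, and $G_I$ refers to the model restricted to $I$, then \cite{SL}
\[
G(0,x)\le G_I(0,x)+\sum_{u\in I,\,v\notin I}G_I(0,u)K(u,v)G(v,x).
\]
Here $G_I(0,x)=0$ for $x\notin I$. The case $x\in I$ follows from the case $x\notin I$ by attaching an extra spin to $x$ and letting its coupling tend to zero.

\item[(D)] $\ln\langle e^{hM}\rangle=\sum_j\ln(1+h^2/\alpha_j^2)$ with real $\alpha_j$. The same holds for a variable with density proportional to $\exp(-\mu x^2/2-\gamma x^4/24)$, $\gamma>0$ \cite{LY}. For even $n$, the $n$th cumulant therefore has modulus $2(n-1)!\sum_j\alpha_j^{-n}$.

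\item[(E)] Let $G_c$ be the critical two-point function on $\Z$. Then $c\le\beta_c\le C$, $\sum_xG_c(x)=\infty$ and $G_c(x)\lesssim(1+|x|)^{\sigma-1}$. These are standard consequences of the infrared bound, of the monotonicity of $G_c$ in $|x|$, and of the sharpness of the transition \cite{IR}.

\item[(F)] Let $\sigma=1/2$ and $B(l)=\sum_{|x|\le l}G_c(x)^2$. There is a function $\psi$ tending to infinity at infinity such that, in the critical chain, for sites at mutual distances at least $l$,
\[
V_4(x_1,\dots,x_4)\le\frac{C}{\psi(B(l))}\sum_u\prod_{i=1}^4G_c(u-x_i).
\]
This is Theorem 1.9 of \cite{Pa}.
\end{enumerate}

\textsc{Truncation}: Fix an even Schwartz function $\rho\ge0$ with $\rho(0)>0$, whose Fourier transform is supported in $[-1,1]$ and satisfies $0\le\hat\rho\le\hat\rho(0)=1$. For example, take a multiple of $f^2$, where $\hat f\ge0$ is smooth, even and supported in $[-\frac12,\frac12]$. For $r\ge1$ define
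\[
K_r(x)=\sigma k_1\int_0^r u^{-\sigma-2}\rho(x/u)\,du\quad(x\ne0),\qquad k=k(r)=k_1r^{-\sigma},
\]
where $\sigma k_1\int_0^\infty v^\sigma\rho(v)dv=\beta_c$. Then $K_r\uparrow K$ as $r\to\infty$. Moreover, $K_r(x)\le C_j|x|^{-1-\sigma}(1+|x|/r)^{-j}$ for every $j$, so that
\begin{equation}\label{Kmom}
\sum_x|x|^jK_r(x)\le C_jr^{j-\sigma}\qquad(j\ge1).
\end{equation}

A prime will denote $r\,d/dr$. The kernel $K_r'(x)=\sigma k\rho(x/r)/r$, which we also use at $x=0$, is nonnegative. By Poisson summation its Fourier series is $\sigma k\hat\rho(rp)$ for $|p|\le\pi$. On the ring the same formula holds at the momenta $p\in(2\pi/L)\Z$. There we only consider $r\le L$, so that $K_r'\lesssim k/r$ in both geometries.

From now on correlations refer to the couplings $K_r$. Their dimensionless forms are
\[
a_n(p)=k^{n/2}r^{1-n/2}\sum_{x_2,\dots,x_n}V_n(0,x_2,\dots,x_n)\cos(px_2),\qquad u_n=a_n(0).
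\]
We write $y=u_2=k\chi$, where $\chi=\sum_xG(x)$, and $q=rp$. When needed, superscripts $\Z$ and $L$ distinguish the line from the ring.

The first lemma shows that $r$ is the characteristic length of the truncated model.

\medskip\noindent\textbf{Lemma 1.} \emph{Let $j\ge1$. On the line, and on the ring for $r\le c_jL$,}
\begin{equation}\label{decay}
\sum_x(1+|x|/r)^jG(x)\le C_jr^\sigma,\qquad |y^L-y^\Z|\le C_j(r/L)^j .
\end{equation}
\emph{As $L\to\infty$, each correlation of the ring tends to that of the line, uniformly in $\sigma$ and in bounded $r$.}

\smallskip\noindent\emph{Proof.} For $1\le|x|\le L/2$, the periodic images add at most $CL^{-1-\sigma}r/L$ to $K_r(x)$, whereas $K(x)-K_r(x)\ge cL^{-1-\sigma}$. Hence, for small $r/L$, we have $G_I\le G_c$ for every interval $I$ of diameter at most $L/2$. On the line this holds for all $I$.

Take an integer $R_0\ge r$ and the submultiplicative weight $\omega(x)=(1+|x|/R_0)^j$. Apply (C) to $I=[-R,R]$, where $R_0\le R\le2R_0$. The sum $\Sigma=\sum_x\omega(x)G(x)$ obeys
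\[
\Sigma\le C_jR_0^\sigma+\Phi(R)\Sigma,\qquad \Phi(R)=\sum_{|u|\le R<|v|}G_c(u)K_r(v-u)\omega(v).
\]
(On the line, work first in a finite interval and maximize $\Sigma$ over the origin.) A given pair $u,v$ occurs for at most $|u-v|$ values of $R$. By (E) and (\ref{Kmom}), the average of $\Phi(R)$ over $R$ is at most $C_j(r/R_0)^{1-\sigma}$. This is below $1/2$ if $R_0$ is a large multiple of $r$, and the first bound follows.

Now let $L/8\le R\le L/4$. In either geometry, let $w(u,v)\ge0$ consist of the couplings across the boundary of $I$ and of the periodic images inside $I$. Removing $w$ leaves the same isolated model on $I$ in both cases. Restoring $w$ linearly and using (B), we get
\[
0\le\chi-\sum_xG_I(0,x)\le\chi\sum_{u,v}G(u)w(u,v).
\]
The average of the last sum over $R$ is at most
\[
\frac CL\sum_{|u|+|z|\ge L/8}G(u)|z|K_r(z)+\chi\sum_{|z|\ge L/2}K_r(z)\le C_j(r/L)^j .
\]
This gives the second bound. For a fixed set $Y$, the same interpolation changes $\langle S_Y\rangle$ by at most $\sum_{x\in Y}\sum_{u,v}G(u-x)w(u,v)$. The average of this quantity tends to zero in the same way. \hfill$\square$

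\subsection*{4. Flow equations}

Let $U$ denote the cumulants with their signs. Differentiating their generating function gives
\[
U(X)'=\frac12\sum_{u,v}K_r'(u-v)\Big[U(X,u,v)+\sum_{Y\subset X}U(Y,u)U(X\setminus Y,v)\Big].
\]
By (A), the products have the sign of $U(X)$, while the first (loop) term has the opposite sign. Summing over positions, we obtain at fixed $p$
\begin{multline}\label{flow}
a_n'=\Big(1-\frac{n(1+\sigma)}2\Big)a_n-\ell_n(p)\\
+\sigma\sum_{i+j=n+2}\Big[\binom{n-2}{j-1}a_iu_j+\binom{n-2}{i-2}\hat\rho(q)a_ia_j\Big],
\end{multline}
where $i,j\ge2$ are even. The two binomials count the splittings which keep $x_1,x_2$ together and those which separate them. The loop term is
\[
\ell_n(p)=\tfrac12k^{n/2}r^{1-n/2}\sum_{x_2,\dots,x_n,u,v}K_r'(u-v)V_{n+2}(0,x_2,\dots,x_n,u,v)\cos(px_2).
\]
Write $\{f\}=\int f\,dq/2\pi$ on the line and $\{f\}=(r/L)\sum_pf$ on the ring. From $V_{n+2}\ge0$ and $0\le K_r'\lesssim k/r$ we have
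\begin{equation}\label{loop}
\begin{gathered}
|\ell_n(p)|\le\ell_n(0)=\tfrac\sigma2\{\hat\rho\,a_{n+2}\}\lesssim u_{n+2},\\
0\le\ell_n(0)-\ell_n(p)\lesssim u_{n+2}-a_{n+2}(p).
\end{gathered}
\end{equation}

We also need a crude bound at a fixed scale. On a large ring, switch on $K_r$ linearly from zero and drop the loop terms, which have the favourable sign. Since $\chi$ is bounded by Lemma 1, induction on $n$ and Gronwall's inequality give
\begin{equation}\label{crude}
u_n\le C(n,r),\qquad 0\le u_n-a_n(p)\le C(n,r)\,p^2 .
\end{equation}
By Fatou's lemma these bounds hold on the line too. There (\ref{flow}) holds in integrated form, by (A) and monotone convergence from finite intervals.

The distance of the truncated model from its mean-field trajectory is measured by
\[
t=\chi^{-1}-k=k(y^{-1}-1).
\]

\noindent\textbf{Lemma 2.} \emph{On the line, $t(\infty)=0$ and $0\le y-1\lesssim u_4$ for all $r\ge1$.}

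\smallskip\noindent\emph{Proof.} Put $z=y-1$. By (\ref{flow}),
\begin{equation}\label{low}
z'=\sigma yz-\ell_2(0),\qquad t'=k\ell_2(0)/y^2,\qquad u_4'=(\eps+4\sigma z)u_4-\ell_4(0).
\end{equation}
By (E), $\chi\to\infty$ as $r\to\infty$. Thus $t$ increases to $0$, and $z\ge0$. By Lemma 1, $z\le Z$ for some constant $Z$.

Write $\ell_2(0)\le C_0u_4$. On any range of scales where $u_4\le\sigma z/2C_0$, we have $z'\ge\sigma z/2$, and so $\int4\sigma z\,d\ln r\le8Z$. Since $\eps\le\sigma/2$, the ratio $u_4/z$ grows there by a factor of at most $e^{8Z}$. Suppose that $u_4<e^{-8Z}\sigma z/2C_0$ at some scale. Then $z'\ge\sigma z/2$ persists at all larger scales, which contradicts $z\le Z$. \hfill$\square$

\medskip
The spins are strongly coupled at the lattice scale. The next lemma shows that the flow reaches weak coupling by itself.

\medskip\noindent\textbf{Lemma 3.} \emph{For every $\eta_1>0$ there is $r_0$ with the following property. For every $r_1>r_0$, we have $u_4\le\eta_1$ on $[r_0,r_1]$ in both geometries, provided $\eps$ and $1/L$ are small enough.}

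\smallskip\noindent\emph{Proof.} We first check that $\beta_c(\sigma)\downarrow\beta_c(1/2)$ as $\sigma\downarrow1/2$. By monotonicity the limit $\beta_*\ge\beta_c(1/2)$ exists. Finite-volume correlations are continuous in $\sigma$. So (E) shows that, at $\sigma=1/2$ and $\beta\le\beta_*$, the free two-point function is $O(|x|^{-1/2})$. But for all except countably many $\beta>\beta_c(1/2)$, this function equals that of the plus state \cite{Le}, which does not decay. Hence $\beta_*=\beta_c(1/2)$.

For $r\le r_1$ we have $K_r\le(1-c(r_1))K$. For small $\eps$, the couplings $K_r$ are therefore dominated by the critical couplings at $\sigma=1/2$. By (A), the bound (F) then applies to our $V_4$ on the line.

At $\sigma=1/2$, the inequality $y\ge1$ and Lemma 1 give $\sum_{|x|\le R}G_c(x)\ge cR^{1/2}$. If $G_c$ were square summable, this sum would be $o(R^{1/2})$. Thus $B(l)\to\infty$.

Now split $\sum V_4(0,x_2,x_3,x_4)$ into three parts.
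\begin{itemize}
\item Terms with some $|x_i|>Nr$ contribute $O(r^{4\sigma}/N)$, by (B) and Lemma 1.
\item Terms with two sites closer than $l$ contribute $O(lr^{3\sigma})$, by (B) and $G\le1$.
\item On the line, the remaining terms contribute $O((Nr)^2/\psi(B(l)))$, by (E) and (F). They are finite in number, so by Lemma 1 the same holds on large rings.
\end{itemize}
If also $r_1^\eps\le2$, we obtain
\[
u_4\lesssim N^{-1}+l\,r^{-2/5}+N^2/\psi(B(l)).
\]
Choose first $N$, then $l$, then $r_0$. \hfill$\square$

\medskip
To describe the weak-coupling regime, we introduce the running coupling $g=u_4/y^4$ and the smooth function
\[
D(q)=1+\sigma\int_0^1u^{-\sigma-1}(1-\hat\rho(uq))\,du\ \ge1 .
\]
Direct calculation gives
\begin{equation}\label{D}
q\frac{dD}{dq}=\sigma(D-\hat\rho),\qquad D(q)=A|q|^\sigma\quad\text{for }|q|\ge1,
\end{equation}
where $A=\sigma\int_0^\infty u^{-\sigma-1}(1-\hat\rho(u))du$. Writing $\hat\rho$ as a Fourier integral, we find
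\begin{equation}\label{amp}
k_1A=\beta_c\int_{-\infty}^\infty\frac{1-\cos x}{|x|^{1+\sigma}}dx=\beta_c\big(2\sqrt{2\pi}+O(\eps)\big).
\end{equation}

\noindent\textbf{Lemma 4.} \emph{For every sufficiently small $\eta>0$ and every $r_0\ge1$ there is $r_1>r_0$ with the following property. Let $\eps\le\eta$, and on the ring let $L/r_0$ be large. Suppose that}
\begin{equation}\label{hyp}
E:=u_4+|y-1|\le\eta
\end{equation}
\emph{on $[r_0,\bar r]$. Then on $[r_1,\bar r]$, with constants independent of $\eta$, $r_0$ and $\bar r$,}
\begin{gather}
g'=\eps g-3\sigma\{\hat\rho/D^3\}g^2+O(g^2E),\label{geq}\\
t'=\tfrac\sigma2\,kg\,\{\hat\rho/D^2\}+O(kgE),\label{teq}\\
u_6=\frac{10u_4^2}{y}+O(u_4^3),\qquad u_8=\frac{280u_4^3}{y^2}+O(u_4^4),\qquad u_{10}=O(u_4^4).\label{tree}
\end{gather}

\noindent\emph{Proof.} We say that an estimate holds \emph{eventually} if it holds up to $\bar r$, starting from a scale which depends only on $r_0$ and $\eta$.

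\textsc{First step}: We bound the higher cumulants. Put $w=(u_{16}/u_4)^{1/6}$. By (D) and H\"older's inequality,
\[
u_n\lesssim u_4w^{n/2-2}\qquad(4\le n\le16).
\]
On the line this follows as a limit from finite intervals. In particular, $u_iu_j\lesssim u_4^2w^5$ when $i+j=18$ and $i,j\ge4$. Hence (\ref{flow}) gives
\[
u_{16}'\le(16\sigma y-8\sigma-7)u_{16}+Cu_4^2w^5 .
\]
By the monotonicity in (A), $u_4'\ge-(1+2\sigma)u_4$. Since $16\sigma y-6\sigma-6=-1+O(\eta)$, we conclude that
\begin{equation}\label{w}
w'\le-w/7+Cu_4 .
\end{equation}
The initial value of $w$ is bounded in terms of $r_0$, by (\ref{crude}) and by $u_4\ge2k^2/r$. The latter bound follows from $V_4(0,0,0,0)=2$. So eventually $w\lesssim\eta$, and then $|u_4'|\lesssim\eta u_4$ by (\ref{loop}) and (\ref{low}).

This slow variation gives a rule which we use repeatedly. Suppose that $f\ge0$ is bounded in terms of $r_0$ and $\eta$ at the starting scale, and that $0\le i\le4$. Then
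\begin{equation}\label{rule}
f'\le-f/7+Cu_4^i\quad\Longrightarrow\quad f\lesssim u_4^i\ \text{ eventually}.
\end{equation}
Indeed, $(f/u_4^i)'\le-f/(8u_4^i)+C$. Applied to (\ref{w}), the rule shows that eventually $u_n\lesssim u_4^{n/2-1}$ for $4\le n\le16$.

\textsc{Second step}: We bound the momentum dependence. Put $d_n=(u_n-a_n)/q^2\ge0$. We have
\[
u_iu_j-\hat\rho\,a_ia_j\le q^2(Cu_iu_j+d_iu_j+u_id_j).
\]
Subtract (\ref{flow}) at $p$ from (\ref{flow}) at $0$, and discard the loop terms using (\ref{loop}). The coefficient of $d_n$ is $n\sigma y-n(1+\sigma)/2-1\le-1$. Therefore
\[
d_n'\le-d_n+C\sum_{i+j=n+2}u_iu_j+C\sum_{i<n}d_iu_{n+2-i}.
\]
By (\ref{crude}) and (\ref{rule}), eventually $d_2\lesssim1$, $d_4\lesssim u_4$ and $d_6\lesssim u_4^2$. Then (\ref{loop}) gives
\begin{equation}\label{loopdiff}
\ell_2(0)-\ell_2(p)=O(q^2u_4),\qquad \ell_4(0)-\ell_4(p)=O(q^2u_4^2).
\end{equation}

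The bound on $d_2$ gives $a_2\ge1/2$ for $|q|\le q_0$, where $q_0>0$ is a constant. For $q_0\le|q|\le1$, integrate $a_2'\ge-\sigma a_2-C\eta$ from the scale $q_0/|p|$. This gives $a_2\ge q_0^\sigma/2-C\eta$. Thus eventually $a_2\ge c$ for all $|q|\le1$. At fixed $p$, the condition $|q|\le1$ is inherited by all smaller scales.

\textsc{Third step}: We amputate the external lines. For $|q|\le1$ put $g_p=a_4/(y^2a_2^2)$, so that $g_0=g$. Written out, (\ref{flow}) reads
\begin{align*}
a_2'&=-\sigma a_2+\sigma\hat\rho a_2^2-\ell_2(p),\\
a_4'&=(2\sigma y+2\sigma\hat\rho a_2-2\sigma-1)a_4-\ell_4(p),\\
a_6'&=(4\sigma y+2\sigma\hat\rho a_2-3\sigma-2)a_6+4\sigma u_4a_4+6\sigma\hat\rho a_4^2-\ell_6(p),\\
u_8'&=(8\sigma y-4\sigma-3)u_8+56\sigma u_4u_6-\ell_8(0).
\end{align*}
In particular,
\begin{equation}\label{gp}
g_p'=\eps g_p-\frac{\ell_4(p)}{y^2a_2^2}+2g_p\Big(\frac{\ell_2(0)}y+\frac{\ell_2(p)}{a_2}\Big).
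\end{equation}
Consider the deviations from the tree approximation:
\begin{align*}
F_1&=q^{-2}\big(a_2^{-1}-D-y^{-1}+1\big),& F_2&=q^{-2}(g_p-g),\\
F_3&=\frac{a_6}{y^4a_2^2}-4ygg_p-6a_2g_p^2,& F_4&=\frac{u_8}{y^8}-280y^2g^3 .
\end{align*}
On differentiation the quadratic terms of the flow cancel. Using (\ref{D}), (\ref{loopdiff}) and the first two steps, we are left with
\begin{align*}
F_1'&=(\sigma-2)F_1+O(u_4),& F_2'&=(\eps-2)F_2+O(u_4^2),\\
F_3'&=(3\sigma-2)F_3+O(u_4^3),& F_4'&=(4\sigma-3)F_4+O\big(u_4^4+u_4|F_3(0)|\big).
\end{align*}
Here $F_3(0)$ is the value at $p=0$. Applying (\ref{rule}) to $|F_1|,\dots,|F_4|$ in turn, we find that eventually $F_i=O(u_4^i)$.

At $p=0$ this proves (\ref{tree}). It also gives $a_2=1/D+O(E)$ on the support of $\hat\rho$. By (\ref{loop}),
\begin{align*}
\ell_2(0)/y^2&=\tfrac\sigma2\,g\,\{\hat\rho a_2^2\}+O(g^2),\\
\ell_4(0)/y^4&=\tfrac\sigma2\,g^2\{\hat\rho a_2^2(4y+6a_2)\}+O(g^3).
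\end{align*}
The first formula and (\ref{low}) give (\ref{teq}). Insert both into (\ref{gp}) at $p=0$. The terms containing $y\{\hat\rho a_2^2\}$ cancel, and (\ref{geq}) remains. \hfill$\square$

\subsection*{5. The running coupling and the finite-size shift}

Put $b=3/(2\pi A^2)$. At $\sigma=1/2$, Eq.~(\ref{D}) gives $\sigma\hat\rho/D^3=\frac12\,d(q/D^2)/dq$, whose integral is $A^{-2}$. By smoothness in $\sigma$ and a Riemann sum estimate,
\begin{equation}\label{b}
3\sigma\{\hat\rho/D^3\}=b+O(\eps+r/L),
\end{equation}
where the term $r/L$ is absent on the line. The left-hand side is also bounded below by a constant $b_0>0$. When $r/L$ is not small, the term $p=0$ ensures this.

We now fix the constants in the following order. Take $\eta$ so small that Lemma 4 applies and the error in (\ref{geq}) is at most $b_0g^2/2$. Take $\eta_1$ much smaller than $\eta$. Take $r_0$ from Lemma 3 and $r_1\ge3$ from Lemma 4. Finally take $\Lambda_0$ large. Since $\Lambda\le\min(\ln L,1/\eps)$, this makes $\eps$ and $1/L$ as small as required. We compare the two geometries at the scale
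\[
r_*=L\Lambda^{-\delta/2}.
\]
By Lemma 1 with large $j$,
\begin{equation}\label{match}
|y^L-y^\Z|\le\Lambda^{-3}\qquad(r\le r_*).
\end{equation}

\noindent\textbf{Lemma 5.} \emph{Condition (\ref{hyp}) holds for all $r\ge r_0$ on the line, and for $r_0\le r\le L$ on the ring. In both cases, for $r\ge r_1$,}
\begin{equation}\label{run}
1/g=b\Lambda(r)+O\big(\ln(2+\Lambda(r))\big).
\end{equation}
\emph{Moreover, $E\lesssim1/\Lambda(r)$ for $r\ge r_1$, except on the ring for $r\ge r_*$, where $E\lesssim\Lambda^{-1+\delta/2}$.}

\smallskip\noindent\emph{Proof.} On $[r_0,r_1]$, condition (\ref{hyp}) follows from Lemmas 2 and 3 and from (\ref{match}). For as long as it holds beyond $r_1$, Eq.~(\ref{geq}) gives $(1/g)'\ge-\eps/g+b_0/2$. Hence
\[
g\le\max\big(g(r_1),\,2\eps/b_0\big)\le2\eta_1 .
\]
Comparison with the equation $\Lambda(r)'=1-\eps\Lambda(r)$ also gives $g\lesssim1/\Lambda(r)$.

On the line, Lemma 2 now shows that $E\le C\eta_1<\eta$, with $C$ independent of $\eta_1$. By continuity, (\ref{hyp}) never fails, and $E\lesssim1/\Lambda(r)$. By (\ref{match}), the same conclusions hold on the ring up to $r_*$.

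For $r_*\le r\le L$ we have $\Lambda(r)=\Lambda+O(\ln\Lambda)$. For as long as (\ref{hyp}) holds, integration of (\ref{teq}) from $r_*$ gives $|t|\lesssim k(r_*)/\Lambda$. Hence $E\lesssim\Lambda^{-1+\delta/2}$, and (\ref{hyp}) persists up to $L$.

Finally, by (\ref{geq}) and (\ref{b}), the difference $v=1/g-b\Lambda(r)$ obeys
\[
v'=-\eps v+O(E+\eps+r/L).
\]
We integrate with the kernel $(u/r)^\eps du/u$. The terms $\eps$ and $r/L$ contribute $O(1)$, and so does $E$ on $[r_*,L]$. The rest is $O(\ln(2+\Lambda(r)))$, because $1/\Lambda(u)=\eps+(\ln\Lambda(u))'$. \hfill$\square$

\medskip\noindent\textbf{Lemma 6.} \emph{Put $\bar g=1/(b\Lambda)$. On the ring, at $r=L$,}
\begin{equation}\label{shift}
\frac1y=1+\frac{\bar g}2+\frac{\bar g\,\zeta(\sigma)}{(2\pi)^\sigma A}+O(\Lambda^{-2+\delta}).
\end{equation}

\noindent\emph{Proof.} Put $\lambda=gk^2r$ and $P_r(p)=1/(kD(rp))$. By (\ref{D}), $P_r'=\sigma\hat\rho/(kD^2)$. Once $r|p|\ge1$, the function $P_r(p)$ equals $P_\infty(p)=1/(k_1A|p|^\sigma)$. Eq.~(\ref{teq}) becomes
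\[
t'=\frac\lambda{2L}\sum_pP_r'(p)+O(kgE),
\]
with $\int dp/2\pi$ in place of $L^{-1}\sum_p$ on the line. Let $\bar\lambda=\bar gk(L)^2L$. By (\ref{run}) and $\eps\le1/\Lambda$, we have for $r\ge r_*$
\[
\lambda=\bar\lambda\left[1+O\Big(\frac{\ln\Lambda+|\ln(r/L)|}\Lambda\Big)\right].
\]
Replace $\lambda$ by $\bar\lambda$. On $[r_*,L]$ the total error in $t'$ is $O(k(r)\Lambda^{-2+\delta/2})$. For $r\ge L$, on the line, it is at most
\[
C\Lambda^{-2}\big[k(r)+k(L)(L/r)^{1-\sigma}(\ln\Lambda+\ln(r/L))\big].
\]
Both errors integrate to $O(k(L)\Lambda^{-2+\delta})$.

Integrate on the line from $r_*$ to $\infty$, where $t$ vanishes, and on the ring from $r_*$ to $L$. The two values of $t(r_*)$ are matched by (\ref{match}). The result is
\begin{equation}\label{sumint}
t^L(L)=\frac{\bar\lambda}2\left[\frac1L\sum_p(P_L-P_{r_*})-\int(P_\infty-P_{r_*})\frac{dp}{2\pi}\right]+O(k(L)\Lambda^{-2+\delta}).
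\end{equation}
Here $P_L(0)=1/k(L)$, and $P_L=P_\infty$ at all other momenta of the ring.

Both differences in (\ref{sumint}) vanish for $r_*|p|\ge1$. We may therefore multiply them by $\phi(r_*p)$, where $\phi$ is even, smooth, compactly supported and equal to $1$ on $[-1,1]$. By Poisson summation, the sum and the integral of the smooth function $\phi P_{r_*}$ agree up to any power of $r_*/L$. For $\phi P_\infty$ we use, with $N=L/(2\pi r_*)$, the formula
\[
\sum_{n\ge1}n^{-\sigma}\phi(n/N)=N^{1-\sigma}\int_0^\infty s^{-\sigma}\phi(s)\,ds+\zeta(\sigma)+O(N^{-j}).
\]
It holds for every $j$ by Mellin inversion, since the Mellin transform of $\phi$ has its only pole at $0$. Up to a negligible error, the bracket in (\ref{sumint}) is thus
\[
\frac1{k(L)L}\left[1+\frac{2\zeta(\sigma)}{(2\pi)^\sigma A}\right].
\]
Division by $k(L)$ gives (\ref{shift}). \hfill$\square$

\subsection*{6. Verification of the scaling law}

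\subsubsection*{The zero mode}

For $r\ge L$, the function $\hat\rho(rp)$ vanishes at all nonzero momenta of the ring. The couplings still missing at $r=L$ are therefore exactly constant, and equal to $k(L)/L$. Put $X=M\sqrt{k(L)/L}$. The full critical measure is the truncated measure at $r=L$, reweighted by $e^{X^2/2}$. Before reweighting, the cumulants of $X$ are $y,-u_4,u_6,\dots$, all taken at $r=L$.

We compare $X$ with a variable $\tilde X$ whose density is proportional to $\exp(-\mu x^2/2-\gamma x^4/24)$. For $\mu$ near $1$ and $\gamma\downarrow0$, Taylor expansion of this one-dimensional integral gives
\begin{gather*}
\frac1{\tilde y}=\mu+\frac\gamma{2\mu}+O(\gamma^2),\qquad\tilde u_4=\frac\gamma{\mu^4}+O(\gamma^2),\\
\tilde u_6=\frac{10\gamma^2}{\mu^7}+O(\gamma^3),\qquad\tilde u_8=\frac{280\gamma^3}{\mu^{10}}+O(\gamma^4),\qquad\tilde u_{10}=O(\gamma^4).
\end{gather*}
So $\tilde X$ also obeys (\ref{tree}).

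Choose $\mu$ and $\gamma$ so that $\tilde y=y$ and $\tilde u_4=u_4$ exactly. This is possible: a small value of $\gamma/\mu^2$ fixes $\tilde u_4/\tilde y^2$ by continuity, and a rescaling then fixes $\tilde y$. By (\ref{run}) and (\ref{shift}),
\begin{equation}\label{mu}
\gamma=\bar g\Big[1+O\Big(\frac{\ln\Lambda}\Lambda\Big)\Big],\qquad
\mu-1=\frac{\bar g\,\zeta(\sigma)}{(2\pi)^\sigma A}+O(\Lambda^{-2+\delta}).
\end{equation}
The term $\bar g/2$ of (\ref{shift}), which came from $p=0$, has cancelled.

It remains to show that the reweighting does not magnify the difference between $X$ and $\tilde X$. Let $W(h)$ and $\tilde W(h)$ be their cumulant generating functions. For $z\ge0$, the function $\ln(1+z)$ differs from its Taylor polynomial of degree four by at most $z^5/5$. Put $h=u_4^{-1/4}v$. Then (D) and (\ref{tree}) give, for all real $h$,
\begin{equation}\label{WW}
|W-\tilde W|\lesssim u_4^3h^6+u_4^4h^8+u_4^4h^{10}\lesssim u_4^{3/2}(1+v^{10}).
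\end{equation}
Next, $z-z^2/2\le\ln(1+z)\le z-z^2/(2+2z)$. In (D) we have $\alpha_j^{-2}\le\sqrt{u_4}$, and by (\ref{shift}) we have $y=1+O(u_4)$. Hence
\begin{equation}\label{tail}
-C(1+v^4)\le W-\frac{h^2}2\le C\sqrt{u_4}\,v^2-\frac{v^4}{24(1+v^2)}\le C-\frac{v^2}{48}.
\end{equation}
The same bounds hold for $\tilde W$.

Write $e^{X^2/2}$ as a Gaussian integral over $h$ and integrate by parts. In the full measure this gives
\[
\langle X^{2n}\rangle=\frac{\int{\rm He}_{2n}(h)\,e^{W(h)-h^2/2}dh}{\int e^{W(h)-h^2/2}dh},
\]
where ${\rm He}_{2n}$ is the monic Hermite polynomial. By (\ref{WW}) and (\ref{tail}), replacing $W$ by $\tilde W$ changes this ratio by $O(u_4^{3/2-n/2})$. After the replacement, the ratio is the $2n$th moment of the density proportional to $\exp[-(\mu-1)x^2/2-\gamma x^4/24]$. Therefore
\begin{equation}\label{mom}
\langle X^{2n}\rangle=\Big(\frac{24}\gamma\Big)^{n/2}\big[m_{2n}(\tilde\theta)+O(\Lambda^{-3/2})\big],\qquad\tilde\theta=(\mu-1)\sqrt{6/\gamma}.
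\end{equation}
Since $\bar g=2\pi A^2/(3\Lambda)$, the constant $A$, which depends on the cutoff, drops out of $\tilde\theta$. By (\ref{mu}) and $\eps\le1/\Lambda$,
\[
\tilde\theta=\frac{\sqrt{4\pi}\,\zeta(\sigma)}{(2\pi)^\sigma\sqrt\Lambda}+O(\Lambda^{-3/2+\delta})=\theta+O(\Lambda^{-3/2+\delta}),
\]
with $\theta$ given by (\ref{theta}). This proves (\ref{main}).

Finally, $\langle M^2\rangle/L=L^\sigma\langle X^2\rangle/k_1$ and $\sqrt{24/\bar g}=6\sqrt\Lambda/(\sqrt\pi A)$. Eqs.~(\ref{amp}), (\ref{mu}) and (\ref{mom}) then give (\ref{chi}). The Theorem is proved. \hfill$\square$

\subsubsection*{Consequences and open problems}

Eq.~(\ref{Q}) covers two regimes. For $\eps\ln L\gg1$ it is the square-root law. For $\eps\ln L\ll1$ its leading correction is
\[
Q_1\Lambda^{-1/2}=\frac{Q_1}{\sqrt{\ln L}}\Big(1+\frac{\eps\ln L}4+\dots\Big),
\]
which is linear in $\eps$. The singularity is therefore rounded unless $L$ is exponentially large in $1/\eps$. At the smallest $\eps$ and the largest chain of \cite{L}, namely $\eps=0.1$ and $L=150\,000$, the factor $L^{-\eps}$ is still about $0.3$.

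\textsc{Nota bene}: Our constants are not explicit. The Theorem decides the behaviour as $\eps\to0$, but it does not give a quantitative account of the data at $\eps\ge0.1$.

For each fixed small $\eps>0$, Eq.~(\ref{chi}) shows that the critical susceptibility of the ring is of exact order $L^\sigma$, as FSS requires. Its amplitude diverges as $\eps^{-1/2}$.

Three problems remain open here. We have not proved that $Q_L$ converges at fixed $\eps>0$, only that its limit points agree up to $O(\eps^{3/2-\delta})$. We have not computed the coefficient of $\eps^{3/2}$. Lastly, Lemma 1 uses $\sigma<1$, so the cases $d=2,3$ need a further argument.

\begin{thebibliography}{99}
\bibitem{T} N.S. Tonchev, \emph{Finite-size scaling and long-range interactions}, arXiv:cond-mat/0412539.
\bibitem{BZ} E. Br\'ezin and J. Zinn-Justin, Nucl. Phys. B \textbf{257}, 867 (1985); J. Rudnick, H. Guo and D. Jasnow, J. Stat. Phys. \textbf{41}, 353 (1985).
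\bibitem{L} E. Luijten, Phys. Rev. E \textbf{60}, 7558 (1999), arXiv:cond-mat/9911005.
\bibitem{CT} H. Chamati and N.S. Tonchev, Phys. Rev. E \textbf{63}, 026103 (2001), arXiv:cond-mat/0005335.
\bibitem{S} G. Slade, Commun. Math. Phys. \textbf{358}, 343 (2018), arXiv:1611.06169.
\bibitem{MPS} E. Michta, J. Park and G. Slade, arXiv:2306.00896.
\bibitem{P} J. Park, arXiv:2511.06321.
\bibitem{LPS} Y. Liu, J. Park and G. Slade, arXiv:2412.08814.
\bibitem{Pa} R. Panis, \emph{Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four}, arXiv:2309.05797.
\bibitem{H} T. Hutchcroft, \emph{Critical long-range percolation I--III}, arXiv:2508.18807, 2508.18808, 2508.18809.
\bibitem{Po} J. Polchinski, Nucl. Phys. B \textbf{231}, 269 (1984).
\bibitem{Sh} S.B. Shlosman, Commun. Math. Phys. \textbf{102}, 679 (1986).
\bibitem{CJN} F. Camia, J. Jiang and C.M. Newman, \emph{Monotonicity of Ursell functions in the Ising model}, arXiv:2207.12247, Theorem 1; the corrected proof is in the erratum, arXiv:2611.09151.
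\bibitem{N} C.M. Newman, Z. Wahrsch. Verw. Gebiete \textbf{33}, 75 (1975).
\bibitem{A} M. Aizenman, Commun. Math. Phys. \textbf{86}, 1 (1982).
\bibitem{SL} B. Simon, Commun. Math. Phys. \textbf{77}, 111 (1980); E.H. Lieb, ibid. \textbf{77}, 127 (1980); H. Duminil-Copin and V. Tassion, ibid. \textbf{343}, 725 (2016) and \textbf{359}, 821 (2018).
\bibitem{LY} T.D. Lee and C.N. Yang, Phys. Rev. \textbf{87}, 410 (1952); B. Simon and R.B. Griffiths, Commun. Math. Phys. \textbf{33}, 145 (1973).
\bibitem{IR} J. Fr\"ohlich, R. Israel, E.H. Lieb and B. Simon, Commun. Math. Phys. \textbf{62}, 1 (1978); A. Messager and S. Miracle-Sol\'e, J. Stat. Phys. \textbf{17}, 245 (1977); M. Aizenman, D.J. Barsky and R. Fern\'andez, ibid. \textbf{47}, 343 (1987); M. Aizenman and R. Fern\'andez, Lett. Math. Phys. \textbf{16}, 39 (1988).
\bibitem{Le} J.L. Lebowitz, J. Stat. Phys. \textbf{16}, 463 (1977).
\end{thebibliography}

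\end{document}
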